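# Flat coupling and separated scales: Product-state approximations for sparse local Hamiltonians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $n$ quantum spins of dimension $d$ with $k$-body interactions on an arbitrary weighted hypergraph, and ask when a factorized wave function captures the ground-state energy. For $k=2$, Brandão and Harrow showed that large degree suffices. For $k\ge3$, the known estimates need of order $n^{k-1}$ interactions, and the case of large constant degree was left open. We settle it: if no two sites share more than a fraction $1/D$ of their interactions, a product state reaches the ground-state energy per term up to $2(k^5d^2\ln d/D)^{1/3}$. The weighted form of the estimate proves a conjecture of Brandão and Harrow. We then treat groups of sites whose degrees lie on well-separated scales. We deduce that every $k$-local Hamiltonian can be replaced, in randomized polynomial time, by one of bounded degree with almost the same ground-state energy per term. Hence the quantum PCP conjecture is equivalent to its bounded-degree version. Both results come from one estimate for the Hartree defect of a system-bath splitting.

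## 1. Introduction

We are interested in spin systems in which every site takes part in many interactions, each involving a few sites. Examples are plaquette models in high dimension, Hamiltonians of quantum codes with many redundant checks, and candidate hard instances for the quantum PCP conjecture. Our aim is to read off from the interaction pattern alone that entanglement contributes little to the energy. We assume no symmetry, spectral gap or commutativity.

### 1.1. The mathematical setting

The Hamiltonian acts on $(\mathbb C^d)^{\otimes n}$ and has the form
$$
H=\sum_{e}h_e,\qquad \|h_e\|\le w_e,\qquad \sum_e w_e=1, \tag{1.1}
$$
where $h_e$ acts on a set $e$ of at most $k$ sites. We compare its lowest eigenvalue $E_0(H)$ with the Hartree energy
$$
E_{\rm prod}(H)=\min\{\langle\varphi,H\varphi\rangle:\ \varphi=\varphi_1\otimes\dots\otimes\varphi_n,\ \|\varphi_i\|=1\}.
$$
The interaction pattern enters through the weighted degrees, the weighted codegrees, and one overlap parameter:
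$$
g_i=\sum_{e\ni i}w_e,\qquad c_{ij}=\sum_{e\ni i,j}w_e,\qquad \eta=\sum_{i<j}\frac{c_{ij}^2}{\max(g_i,g_j)}. \tag{1.2}
$$
For a $D$-regular graph with equal weights, $\eta=1/D$.

Our viewpoint and terminology draw on the analysis of system-bath dynamics by Burghardt, Carles, Fermanian Kammerer, Lasorne and Lasser [10]. There, the whole error of a product ansatz is carried by the doubly centred coupling
$$
W-\langle W\rangle_x-\langle W\rangle_y+\langle W\rangle .
$$
For a product coupling, this is a fluctuation of the system times a fluctuation of the bath. It is small when the coupling is flat, that is, when its mixed second derivative is small.

A similar quantity appears for ground states when we split off one subsystem at a time. The numbers $c_{ij}$ are analogous to the mixed derivatives. The main difficulty is that the bath may have macroscopic fluctuations in a ground state. We construct a state of slightly higher energy in which the variance of the bath factor can be replaced by a double commutator with $H$ (Lemma 4.1). Flatness makes this commutator small.

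### 1.2. Relation with previous work

For $k=2$ on a $D$-regular graph, Brandão and Harrow [8] proved
$$
E_{\rm prod}-E_0\le12\,(d^2\ln d/D)^{1/3}.
$$
Their proof conditions on measurements of randomly chosen sites, following Raghavendra and Tan [15]. For weighted graphs they obtained a weaker bound and conjectured an improvement [8, §2.1.3]. For $k\ge3$, they point out that their method needs $n^{k-1}/\varepsilon^{O(1)}$ terms to reach error $\varepsilon$, so that it does not cover large constant degree. They also explain why perturbation gadgets do not help [8, §2.1.4].

The best general bound we know for $k\ge3$ is due to Bergamaschi [7]. For $m$ terms of equal weight and fixed $k,d$, it is $O((n^{k-1}/m)^{1/3})$. This is still the bound used in the recent work [6]. For sparse hypergraphs, Aharonov and Eldar [2] placed the approximation of $E_0$ in NP under a local expansion hypothesis, provided that all terms commute. Other recent progress concerns fermionic Gaussian states [14] and permutation-invariant states [13]. The latter work, like ours, exploits the optimality conditions of an auxiliary variational problem.

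Degree reduction is a basic step in the theory of classical PCPs [11]. It copies variables, and the lack of a quantum analogue of copying is a known obstacle [1]. Aharonov and Zhou [3] showed that degree reduction with interactions of bounded strength is impossible in general if the ground space and the spectral gap must be simulated. This leaves open reductions that preserve only the energy. Random sampling of terms is a standard way to bound the average degree, but it does not bound the maximal degree. We are not aware of an earlier reduction that does so for general $k$-local Hamiltonians.

### 1.3. Flat coupling

Our first result, Proposition 3.1, implies that
$$
0\le E_{\rm prod}(H)-E_0(H)\le \tfrac52\,k\,\big(\eta\,d^2\ln d\big)^{1/3}
$$
for every Hamiltonian (1.1). The exponent does not deteriorate with $k$, and the prefactor is polynomial in $k$ and $d$.

If two sites share at most one term, then of order $n/\varepsilon^3$ terms suffice for error $\varepsilon$, in place of $n^{k-1}/\varepsilon^3$. The estimate contains the two ground-state bounds quoted above. It also proves the weighted conjecture of [8] (Corollary 3.6), and it gives a version of the theorem of [2] without commutativity (Corollary 3.7).

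### 1.4. Degree reduction via separation of scales

In the second part we make no assumption on $\eta$. We show that groups of sites with very different degrees decouple from each other, although each group may remain highly entangled (Proposition 5.1). A decoupled group can be copied.

This leads to Proposition 5.2. For fixed $k,d,\varepsilon$, every Hamiltonian (1.1) can be turned into an equally weighted one of bounded degree, with the same $k$ and $d$, while $E_0$ changes by at most $\varepsilon$.

## 2. Assumptions

We first fix the class of Hamiltonians and then collect the algebra of a single system-bath splitting.

### 2.1. Assumptions on locality and weights

**Assumption 2.1.** We have $k,d\ge2$. The sum (1.1) is finite, the $h_e$ are Hermitian, and $w_e>0$. Each term comes with a set of at most $k$ sites, also denoted by $e$, outside of which it acts as the identity. These supports may be empty or repeated. Every site has $g_i>0$.

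By counting,
$$
\sum_ig_i\le k,\qquad \sum_{j\ne i}c_{ij}\le(k-1)g_i,\qquad\sum_{i<j}c_{ij}\le\binom k2 .
$$
Therefore
$$
\eta\le\binom k2\max_{i\ne j}\frac{c_{ij}}{\max(g_i,g_j)},\qquad \eta\le\frac{k-1}{2}\,n\,\max_{i\neq j}c_{ij}. \tag{2.1}
$$

*Remark 2.2.* Let $\delta_iH=H-d^{-1}\mathbb 1_i\otimes\operatorname{tr}_iH$. Then $\delta_i\delta_j$ annihilates every term whose support misses $i$ or $j$, so $\|\delta_i\delta_jH\|\le4c_{ij}$. In this sense, smallness of $\eta$ is a discrete form of the flatness condition of [10].

*Example 2.3.* For $k\ge3$, large degree alone is not enough. Take $p$ pairs of qubits and $p$ control qubits, and set
$$
H=p^{-2}\sum_{a,b=1}^p\mathrm{Swap}_a\otimes|0\rangle\langle0|_b ,
$$
where $\mathrm{Swap}_a$ exchanges the qubits of the $a$-th pair. Every site lies in $p$ terms, yet $E_0=-1$ and $E_{\rm prod}=0$. Here $\eta\ge1$.

### 2.2. System-bath splittings

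Split the sites into a system $A$ and a bath $B$. Let $\psi\in\mathcal H_A\otimes\mathcal H_B$ be a unit vector with reduced states $\psi_A,\psi_B$. The *Hartree defect* of a Hermitian operator $W$ is
$$
\mathcal R_\psi(W)=\langle\psi,W\psi\rangle-\operatorname{tr}\big(W\,(\psi_A\otimes\psi_B)\big).
$$
This is the expectation in $\psi$ of the doubly centred coupling, with partial averages taken in $\psi_A$ and $\psi_B$. It is linear in $W$ and vanishes on operators acting on one side only. For $W=X\otimes L$, it is the covariance of $X$ and $L$.

For a unit vector $\varphi\in\mathcal H_A$, let $H^\varphi=\langle\varphi|H|\varphi\rangle$, an operator on $\mathcal H_B$. It is a sum of terms of norm at most $w_e$, with supports $e\cap B$. Averaging over the eigenvectors of $\psi_A$ gives
$$
\min_\varphi E_0(H^\varphi)\le\operatorname{tr}\big(H\,(\psi_A\otimes\psi_B)\big)=\langle\psi,H\psi\rangle-\mathcal R_\psi(H). \tag{2.2}
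$$

**Lemma 2.4.** *Let $A_0\subset A$ and $N=d^{|A_0|}$. Let $(X_\alpha)$ be a Hilbert–Schmidt orthonormal basis of the Hermitian operators on $\mathcal H_{A_0}$. Consider Hermitian operators $h=\sum_\alpha X_\alpha\otimes L_\alpha$ and $h'=\sum_\alpha X_\alpha\otimes L'_\alpha$, with $L_\alpha,L'_\alpha$ acting on $B$. Then $\sum_\alpha X_\alpha^2=N\mathbb 1$, and for every operator $T$ on $\mathcal H_A\otimes\mathcal H_B$,*
$$
\Big\|\sum_\alpha[L'_\alpha,[T,L_\alpha]]\Big\|\le4N\,\|h\|\,\|h'\|\,\|T\|.
$$

The proof is in Appendix A.

## 3. Flat coupling

This section contains the estimates that are effective when $\eta$ is small. Throughout, we write
$$
\varepsilon_*=3\Big(\tfrac12k^2(k-1)\,\eta\,d^2\ln d\Big)^{1/3}.
$$

### 3.1. Error estimates for the ground-state energy

**Proposition 3.1.** *Under Assumption 2.1, number the sites so that $g_1\ge\dots\ge g_n$. Then*
$$
0\le E_{\rm prod}(H)-E_0(H)\le3\Big(\frac{k-1}2\,d^2\ln d\Big)^{1/3}\sum_{i=1}^n\Big(g_i\sum_{j>i}c_{ij}^2\Big)^{1/3}\le\varepsilon_* .
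$$

The proof is given in Section 4. The next two examples follow from (2.1).

*Example 3.2.* If $c_{ij}\le\max(g_i,g_j)/D$ for all $i\ne j$, then
$$
\varepsilon_*\le2\,(k^5d^2\ln d/D)^{1/3}.
$$
For instance, place the spins on the links of a periodic hypercubic lattice of dimension $\nu\ge2$ and side at least $3$. Allow arbitrary plaquette terms of equal weight and arbitrary one-link terms. Then $k=4$ and $D=2(\nu-1)$. For fixed $d$, the error is $O(\nu^{-1/3})$, uniformly in the volume.

*Example 3.3.* Suppose that there are $m$ terms of weight $1/m$, and that two sites share at most $\kappa$ of them. Then
$$
\varepsilon_*\le2\Big(k^4d^2\ln d\;\frac{\kappa n}m\Big)^{1/3}.
$$
Distinct supports always allow $\kappa=n^{k-2}$, which recovers the ground-state bound of [7]. If $\kappa$ is bounded, a large constant average degree suffices.

*Remark 3.4.* For $k=2$ on a $D$-regular graph, we recover the bound of [8] with the constant $4$ in place of $12$.

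### 3.2. Error estimates for reduced states

By duality, the energy estimate extends to all states. A state is *separable* if it is a mixture of product states of all $n$ sites. We write $\rho_e$ for the reduced state on $e$. The remaining results of this section are proved in Appendix B.

**Proposition 3.5.** *For supports and weights as in Assumption 2.1, and for every state $\rho$, there is a separable state $\sigma$ such that*
$$
\sum_ew_e\|\rho_e-\sigma_e\|_1\le\varepsilon_* .
$$

**Corollary 3.6.** *Let $G$ be a symmetric matrix with zero diagonal and nonnegative entries of total sum $1$. Assume $\pi_j=\sum_iG_{ij}>0$, and put $P_{ij}=G_{ij}/\pi_j$. For every state $\rho$ there is a separable state $\sigma$ such that*
$$
\sum_{i,j}G_{ij}\|\rho_{ij}-\sigma_{ij}\|_1\le4\Big(d^2\ln d\,\sum_{i,j}\pi_iP_{ij}^2\Big)^{1/3}.
$$
*The same bound holds with $\pi_jP_{ij}^2$ in place of $\pi_iP_{ij}^2$.*

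The bound in [8, §2.1.3] is
$$
14\big(d^4\ln d\,\operatorname{tr}(P^2)\|\pi\|_2^2\big)^{1/8}+\|\pi\|_2^2 .
$$
It is conjectured there that $\operatorname{tr}(P^2)\|\pi\|_2^2$ can be replaced by a power of $\sum_{i,j}\pi_iP_{ij}^2$. Corollary 3.6 proves this.

### 3.3. Classical witnesses

**Corollary 3.7.** *Fix $k$ and $d$. The problem of deciding whether $E_0(H)\le a$ or $E_0(H)\ge b$ is in NP whenever $b-a\ge\varepsilon_*+1/\mathrm{poly}(n)$.*

*In particular, suppose that the weights are equal, that every site lies in $\Delta$ terms, and that any two sites together meet at least $2\Delta(1-\xi)$ terms. Then $\varepsilon_*\le2(2\xi\,k^5d^2\ln d)^{1/3}$.*

The last hypothesis is the local expansion of [2], required only for sets of two sites. For commuting terms, the error in [2] is linear in $\xi$. We obtain a smaller power of $\xi$, but allow arbitrary terms.

## 4. An exemplary proof

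We now state the estimate on which the paper rests and use it to prove Proposition 3.1. The argument for separated scales follows the same pattern and is given in Appendix C.

**Lemma 4.1.** *Let $H$ be Hermitian on a finite-dimensional space $\mathcal H_A\otimes\mathcal H_B$, and let $\theta>0$. There is a unit vector $\psi$ such that*
$$
\langle\psi,H\psi\rangle\le E_0(H)+\theta\ln\dim\mathcal H_A, \tag{4.1}
$$
*and such that, for all finite families of Hermitian operators $X_\alpha$ on $\mathcal H_A$ and $L_\alpha$ on $\mathcal H_B$,*
$$
\Big|\mathcal R_\psi\Big(\sum_\alpha X_\alpha\otimes L_\alpha\Big)\Big|^2\le\frac1{4\theta}\,\Big\|\sum_\alpha X_\alpha^2\Big\|\;\Big\|\sum_\alpha[L_\alpha,[H,L_\alpha]]\Big\|. \tag{4.2}
$$

Inequality (4.2) resembles Bogoliubov's inequality for Gibbs states. The vector $\psi$ minimizes the energy plus $\theta$ times the entanglement entropy; see Appendix A. We shall optimize over $\theta$ by means of
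$$
\inf_{\theta>0}\big(a\theta+b\theta^{-1/2}\big)=3\,(ab^2/4)^{1/3},\qquad a,b\ge0. \tag{4.3}
$$

**Proof of Proposition 3.1.** We freeze the sites in order of decreasing degree. Set $H_0=H$. Given $H_{i-1}$ on the sites $i,\dots,n$, choose a unit vector $\varphi_i\in\mathbb C^d$ that minimizes $E_0(H_{i-1}^{\varphi_i})$, and set $H_i=H_{i-1}^{\varphi_i}$. The number $H_n$ is the energy of $\varphi_1\otimes\dots\otimes\varphi_n$.

With $v_i=\sum_{j>i}c_{ij}^2$, we claim that
$$
E_0(H_i)-E_0(H_{i-1})\le3\Big(\frac{k-1}2\,d^2\ln d\;g_iv_i\Big)^{1/3}. \tag{4.4}
$$

• *The splitting.* Take $A=\{i\}$ and $B=\{i+1,\dots,n\}$. We keep the notation $h_e$ for the terms of $H_{i-1}$ and put $e'=e\cap B$. Let $(X_\alpha)$ be the basis of Lemma 2.4 for the site $i$. For $e\ni i$, write
$$
h_e=\sum_\alpha X_\alpha\otimes L_{e\alpha},\qquad\text{and put}\qquad L_\alpha=\sum_{e\ni i}L_{e\alpha}.
$$
The operator $L_{e\alpha}$ acts on $e'$. Let $\psi$ be given by Lemma 4.1 for $H_{i-1}$. Terms that do not contain $i$ have no defect, so
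$$
|\mathcal R_\psi(H_{i-1})|^2\le\frac d{4\theta}\,\mathcal K,\qquad \mathcal K=\Big\|\sum_{e,f\ni i}\ \sum_q\ \sum_\alpha[L_{f\alpha},[h_q,L_{e\alpha}]]\Big\|, \tag{4.5}
$$
where $q$ runs over all terms.

• *The double commutator.* By Lemma 2.4, a triple $(e,f,q)$ contributes at most $4d\,w_ew_fw_q$ to $\mathcal K$. It contributes nothing unless $q'$ meets $e'$ and $f'$ meets $q'\cup e'$. We distinguish two cases, and use that $g_j\le g_i$ for all $j\in B$.

Suppose first that $e'\cap f'\ne\emptyset$. Such pairs $(e,f)$ have total weight at most $\sum_{j>i}c_{ij}^2=v_i$. For each $e$, the terms $q$ that meet $e'$ have total weight at most $\sum_{j\in e'}g_j\le(k-1)g_i$. Hence these triples have total weight at most $(k-1)g_iv_i$.

Suppose next that $e'\cap f'=\emptyset$. Then $q'$ contains two distinct sites $j\in e'$ and $l\in f'$. Since $2c_{ij}c_{il}\le c_{ij}^2+c_{il}^2$, these triples have total weight at most
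$$
\sum_qw_q\sum_{\substack{j,l\in q'\\ j\ne l}}c_{ij}c_{il}\le(k-1)\sum_qw_q\sum_{j\in q'}c_{ij}^2=(k-1)\sum_{j>i}g_jc_{ij}^2\le(k-1)g_iv_i .
$$
Together, the two cases give $\mathcal K\le8(k-1)\,d\,g_iv_i$.

• *Conclusion.* By (2.2), (4.1) and (4.5), for every $\theta>0$,
$$
E_0(H_i)-E_0(H_{i-1})\le\theta\ln d+d\sqrt{2(k-1)g_iv_i/\theta}.
$$
Now (4.3) gives (4.4), and summing over $i$ gives the first upper bound of the proposition. The ordering of the sites implies $\sum_iv_i/g_i=\eta$. By Hölder's inequality,
$$
\sum_i(g_iv_i)^{1/3}=\sum_ig_i^{2/3}(v_i/g_i)^{1/3}\le k^{2/3}\eta^{1/3},
$$
which gives the second upper bound. The lower bound is the variational principle. $\square$

## 5. Degree reduction via separation of scales

Example 2.3 shows that sites of high degree can be strongly entangled with each other. We now show that they can still be separated, as a group, from all sites of much lower degree. The results of this section are proved in Appendix C.

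### 5.1. Approximation for separated scales

**Proposition 5.1.** *Under Assumption 2.1, let the sites be partitioned into classes $V_1,\dots,V_s$. Let $K\ge1$, and suppose that $g_i\ge Kg_j$ whenever $i\in V_a$, $j\in V_b$ and $a<b$. Then there are unit vectors $\Phi_a\in\mathcal H_{V_a}$ such that $\Phi=\Phi_1\otimes\dots\otimes\Phi_s$ satisfies*
$$
\langle\Phi,H\Phi\rangle\le E_0(H)+2k\Big(\frac{k\,d^{2k-2}\ln d}{K}\Big)^{1/3}.
$$

The error depends neither on the number of classes nor on their sizes.

### 5.2. The reduction result

**Proposition 5.2.** *Fix $k,d\ge2$ and $\varepsilon\in(0,1)$. There are an integer*
$$
\Delta\le\exp\big(Ck^2\varepsilon^{-1}\ln(d/\varepsilon)\big),
$$
*with $C$ an absolute constant, and a randomized polynomial-time algorithm with the following property. Given $H$ as in Assumption 2.1, with rational weights, it outputs a Hamiltonian*
$$
H'=\frac1{m'}\sum_{t=1}^{m'}h'_t,\qquad\|h'_t\|\le1,
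$$
*on $O(n)$ sites of dimension $d$. Each term acts on at most $k$ sites, and each site lies in at most $\Delta$ terms. With probability at least $9/10$,*
$$
|E_0(H')-E_0(H)|\le\varepsilon .
$$
*Every nonzero $h'_t$ is a copy of one of the operators $h_e/w_e$.*

The algorithm creates gaps between the degrees, copies each class in proportion to its degree, and samples terms. The first step is a pigeonhole argument in the manner of Baker [5]. For $k=2$, a splitting into high and low degrees already appears in the algorithms for planar and minor-free graphs in [8, 7].

The quantum PCP conjecture [1] asserts that, for some constants $k,d$ and $\varepsilon_0>0$, it is QMA-hard to distinguish $E_0(H)\le a$ from $E_0(H)\ge a+\varepsilon_0$. Taking $\varepsilon=\varepsilon_0/3$ in Proposition 5.2 gives the following.

**Corollary 5.3.** *Under randomized reductions, the quantum PCP conjecture for Hamiltonians (1.1) with arbitrary weights and degrees is equivalent to the conjecture for equal weights and bounded degree, with the same $k$ and $d$.*

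*Remark 5.4.* Bounded degree is the setting of the gadgets of [9], which reduce $k$ to $2$ with a small extensive error. Proposition 5.2 does not conflict with [3], since we do not simulate the ground space.

## 6. An explicit example

We finally show that no estimate as in Example 3.2 can decay faster than $D^{-1/2}$. Our trial state is a shallow circuit of commuting gates, of the kind used in [4].

**Proposition 6.1.** *Let $k\ge2$, and let $D\ge\max(k,4)$ be a power of two. There is an equally weighted qubit Hamiltonian, with supports of size $k$, in which every site lies in $D$ terms, two sites share at most one term, and*
$$
E_{\rm prod}(H)-E_0(H)\ge\frac1{10\sqrt D}.
$$

**Proof.** The sites are the pairs $(s,x)\in\{1,\dots,k\}\times\mathbb F_D$. Fix distinct elements $t_1=0,t_2=1,t_3,\dots,t_k$ of $\mathbb F_D$. To $(x,y)\in\mathbb F_D^2$ we attach the support
$$
\{(s,\,x+t_s(y-x)):1\le s\le k\}.
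$$
An affine function is determined by two of its values, so the degrees and codegrees are as stated.

Let $J$ be a Hadamard matrix of order $D$, so that $J_{xy}=\pm1$ and $\|J\|=\sqrt D$. With Pauli matrices $\mathsf X,\mathsf Y,\mathsf Z$, set
$$
h_{xy}=\frac1{2D^2}\Big(J_{xy}\,\mathsf X_{1,x}\mathsf Y_{2,y}-D^{-1/2}(\mathsf Z_{1,x}+\mathsf Z_{2,y})\Big).
$$
This term acts trivially on the other sites of its support, and $\|h_{xy}\|\le D^{-2}$.

In a product state, let $u_x=\langle\mathsf X_{1,x}\rangle$ and $v_y=\langle\mathsf Y_{2,y}\rangle$. Then $\langle\mathsf Z_{1,x}\rangle\le1-u_x^2/2$ and $\langle\mathsf Z_{2,y}\rangle\le1-v_y^2/2$. Hence
$$
2D^2\langle H\rangle\ge-\sqrt D\,|u||v|-2D^{3/2}+\tfrac12\sqrt D\,(|u|^2+|v|^2)\ge-2D^{3/2}.
$$

Now consider the state $\exp\big(-\frac{\mathrm i\tau}2\sum_{x,y}J_{xy}\mathsf X_{1,x}\mathsf X_{2,y}\big)|0\dots0\rangle$. Expanding the commuting factors gives
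$$
\langle\mathsf Z_{1,x}\rangle=\langle\mathsf Z_{2,y}\rangle=\cos^D\tau,\qquad\langle\mathsf X_{1,x}\mathsf Y_{2,y}\rangle=-J_{xy}\sin\tau\cos^{D-1}\tau .
$$
For $\tan\tau=1/(2\sqrt D)$ we obtain
$$
2D^2\langle H\rangle=-\tfrac52D^{3/2}\Big(1+\frac1{4D}\Big)^{-D/2}\le-\tfrac52e^{-1/8}D^{3/2}\le-\tfrac{11}5D^{3/2}.
$$
Comparing the two bounds proves the claim. $\square$

## 7. Conclusion and outlook

Product states approximate the ground-state energy of $k$-local Hamiltonians of large constant degree, as long as the codegrees are comparatively small (Proposition 3.1). Some condition on the codegrees is necessary (Example 2.3). Without any such condition, degrees on different scales still decouple (Proposition 5.1), and this yields a general degree reduction (Proposition 5.2).

Three questions are not answered here.

- We do not determine the optimal power of $D$. Propositions 3.1 and 6.1 place it between $1/3$ and $1/2$, for every $k$.
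- Freezing a site discards its entropy, so our argument does not estimate the free energy at positive temperature.
- Our degree reduction has an additive error, and its degree grows as that error decreases. An iteration like Dinur's [11] would need a reduction that preserves very small promise gaps up to a constant factor.

## Appendix A. General estimation lemmas

**Proof of Lemma 2.4.** The sum $\sum_\alpha X_\alpha^2$ does not depend on the orthonormal basis. For the basis of symmetrized and antisymmetrized matrix units, it equals $N\mathbb 1$.

The $L_\alpha$ are Hermitian, and orthonormality gives
$$
\sum_\alpha L_\alpha^2=\operatorname{tr}_{A_0}(h^2)\le N\|h\|^2 .
$$
The same holds for $h'$. For any operator $S$, write $\sum_\alpha L'_\alpha SL_\alpha$ as a row times a diagonal times a column. This shows that
$$
\Big\|\sum_\alpha L'_\alpha SL_\alpha\Big\|\le\Big\|\sum_\alpha L_\alpha'^2\Big\|^{1/2}\|S\|\,\Big\|\sum_\alpha L_\alpha^2\Big\|^{1/2}\le N\|h\|\,\|h'\|\,\|S\|.
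$$
Apply this bound, or the one with $h$ and $h'$ exchanged, with $S=T$ or $S=\mathbb 1$ to the four terms of
$$
[L',[T,L]]=L'TL-L'LT-TLL'+LTL'.\qquad\square
$$

The proof of Lemma 4.1 uses two standard inequalities. Let $S(\rho)=-\operatorname{tr}\rho\ln\rho$.

- *Holevo's bound* [12]. If a state $\rho_s$ is prepared with probability $q_s$ and then measured, the mutual information between $s$ and the outcome is at most $S(\sum_sq_s\rho_s)-\sum_sq_sS(\rho_s)$.
- *Pinsker's inequality.* The relative entropy of two probability vectors is at least half the square of their $\ell^1$ distance.

**Proof of Lemma 4.1.** Let $\psi$ minimize the continuous function
$$
\mathcal F(\psi)=\langle\psi,H\psi\rangle+\theta S(\psi_A)
$$
on the unit sphere. Since $0\le S(\psi_A)\le\ln\dim\mathcal H_A$, comparison with a ground state gives (4.1). Below, $\langle\cdot\rangle$ denotes the expectation in $\psi$.

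• *A weak measurement of the bath.* Fix Hermitian operators $X$ on $\mathcal H_A$ and $L$ on $\mathcal H_B$. For small $\tau>0$, define
$$
M_\pm=\frac{\cos\tau L\pm\sin\tau L}{\sqrt2},\qquad q_\pm=\|M_\pm\psi\|^2>0,\qquad\psi^\pm=\frac{M_\pm\psi}{\sqrt{q_\pm}}.
$$
Then $M_\pm^2=\frac12(\mathbb 1\pm\sin2\tau L)$. These operators act on $B$ and sum to the identity, so $\sum_\pm q_\pm\psi^\pm_A=\psi_A$. Moreover,
$$
\sum_\pm M_\pm HM_\pm=\frac12\sum_\pm e^{\pm\mathrm i\tau L}He^{\mp\mathrm i\tau L}=H+\frac{\tau^2}2[L,[H,L]]+O(\tau^4).
$$
By minimality, $\sum_\pm q_\pm\mathcal F(\psi^\pm)\ge\mathcal F(\psi)$. With $\chi=S(\psi_A)-\sum_\pm q_\pm S(\psi^\pm_A)$, this reads
$$
\theta\chi\le\frac{\tau^2}2\langle[L,[H,L]]\rangle+O(\tau^4). \tag{A.1}
$$
Concavity of the entropy gives $\chi\ge0$, and hence $\langle[L,[H,L]]\rangle\ge0$.

• *The information gained.* Write $X=\sum_\lambda\lambda\Pi_\lambda$ for the spectral decomposition and put $p_\lambda=\langle\Pi_\lambda\rangle$. We discard the values with $p_\lambda=0$ and set
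$$
r_\lambda=\frac{\langle\Pi_\lambda\otimes\sin2\tau L\rangle}{p_\lambda},\qquad\bar r=\sum_\lambda p_\lambda r_\lambda .
$$
If $\psi_A^\pm$ is prepared with probability $q_\pm$ and $X$ is measured, the pair $(\pm,\lambda)$ has probability $\frac12p_\lambda(1\pm r_\lambda)$. Its mutual information is the average over $\lambda$ of the relative entropy of $\frac12(1\pm r_\lambda)$ with respect to $\frac12(1\pm\bar r)$. The inequalities of Holevo and Pinsker therefore give
$$
\chi\ge\frac12\sum_\lambda p_\lambda(r_\lambda-\bar r)^2 .
$$
By the Cauchy–Schwarz inequality,
$$
\mathcal R_\psi(X\otimes\sin2\tau L)^2=\Big(\sum_\lambda p_\lambda\,\lambda\,(r_\lambda-\bar r)\Big)^2\le2\langle X^2\rangle\,\chi .
$$
Insert (A.1), divide by $4\tau^2$, and let $\tau\to0$. We obtain
$$
\mathcal R_\psi(X\otimes L)^2\le\frac1{4\theta}\langle X^2\rangle\,\langle[L,[H,L]]\rangle. \tag{A.2}
$$

• *Summation.* The vector $\psi$ does not depend on $X$ or $L$. Apply (A.2) to each pair $(X_\alpha,L_\alpha)$, take square roots and sum. The Cauchy–Schwarz inequality in $\alpha$ gives (4.2). $\square$

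## Appendix B. Proof of error estimates: flat coupling

**Proof of Proposition 3.5.** Let $\mathcal C$ be the set of Hamiltonians (1.1) with the given supports and weights. Both $\mathcal C$ and the set of separable states are compact and convex. By trace-norm duality and the minimax theorem for bilinear functions,
$$
\min_\sigma\sum_ew_e\|\sigma_e-\rho_e\|_1=\min_\sigma\max_{H\in\mathcal C}\operatorname{tr}H(\sigma-\rho)=\max_{H\in\mathcal C}\big(E_{\rm prod}(H)-\operatorname{tr}H\rho\big).
$$
Since $\operatorname{tr}H\rho\ge E_0(H)$, Proposition 3.1 bounds the right-hand side by $\varepsilon_*$. $\square$

**Proof of Corollary 3.6.** Give the edge $\{i,j\}$ the weight $2G_{ij}$, omitting edges of weight zero. Then $g_i=2\pi_i$ and
$$
\eta=\sum_{i,j}\frac{G_{ij}^2}{\max(\pi_i,\pi_j)}\le\sum_{i,j}\pi_jP_{ij}^2 .
$$
By the inequality of arithmetic and geometric means, also
$$
\sum_{i,j}\pi_iP_{ij}^2=\sum_{i<j}G_{ij}^2\Big(\frac{\pi_i}{\pi_j^2}+\frac{\pi_j}{\pi_i^2}\Big)\ge\sum_{i<j}\frac{2G_{ij}^2}{\sqrt{\pi_i\pi_j}}\ge\eta .
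$$
For $k=2$ we have $\varepsilon_*=3(2\eta\,d^2\ln d)^{1/3}\le4(\eta\,d^2\ln d)^{1/3}$. Now apply Proposition 3.5. $\square$

**Proof of Corollary 3.7.** The witness is a product state, specified to inverse polynomial precision. Its energy can be computed classically in polynomial time. If $E_0\le a$, some product state has energy at most $a+\varepsilon_*$. If $E_0\ge b$, every product state has energy at least $b$.

Under the expansion hypothesis, two sites share at most $2\xi\Delta$ terms. Hence Example 3.2 applies with $D=1/(2\xi)$. $\square$

## Appendix C. Proof of error estimates: separated scales

### C.1. Proof of Proposition 5.1

We freeze the classes in the order $V_1,\dots,V_s$, as we froze the sites in Section 4. Thus $H_0=H$ and $H_a=H_{a-1}^{\Phi_a}$, where $\Phi_a$ minimizes $E_0(H_{a-1}^{\Phi_a})$. The last step costs nothing.

For $a<s$, put
$$
A=V_a,\qquad B=\bigcup_{b>a}V_b,\qquad\Gamma_a=\sum_{i\in A}g_i,\qquad g=\max_{j\in B}g_j .
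$$
The separation hypothesis gives $|A|\le\Gamma_a/(Kg)$. Let $\psi$ be given by Lemma 4.1 for $H_{a-1}$.

Only terms that meet both $A$ and $B$ have a defect. For such a term, apply Lemma 2.4 with $A_0=e\cap A$ and $N\le d^{k-1}$, and write $h_e=\sum_\alpha X_\alpha\otimes L_\alpha$. The $L_\alpha$ act on $e\cap B$, and the terms that meet this set have total weight at most $kg$. Hence
$$
\Big\|\sum_\alpha[L_\alpha,[H_{a-1},L_\alpha]]\Big\|\le4Nw_e^2\,kg .
$$
Now (4.2) yields
$$
|\mathcal R_\psi(h_e)|\le w_e\,d^{k-1}\sqrt{kg/\theta}.
$$
The terms that meet $A$ have total weight at most $\Gamma_a$. By (2.2) and (4.1),
$$
E_0(H_a)-E_0(H_{a-1})\le\theta\,\frac{\Gamma_a\ln d}{Kg}+\Gamma_a\,d^{k-1}\sqrt{kg/\theta}.
$$
By (4.3), the infimum of the right-hand side over $\theta$ is
$$
3\Gamma_a\Big(\frac{k\,d^{2k-2}\ln d}{4K}\Big)^{1/3}.
$$
Sum over $a$, using $\sum_a\Gamma_a\le k$ and $3\cdot4^{-1/3}\le2$. $\square$

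### C.2. Proof of Proposition 5.2

We use the matrix Hoeffding inequality [16, Theorem 1.3] in the following form. If $Y_1,\dots,Y_m$ are independent centred random Hermitian matrices of size $N$, with $\|Y_t\|\le2$, then
$$
\mathbb P\Big(\Big\|\frac1m\sum_tY_t\Big\|\ge\varepsilon\Big)\le2N\exp(-m\varepsilon^2/32). \tag{C.1}
$$
It suffices to prove the proposition with error $5\varepsilon$. Put
$$
K=\lceil8k^4d^{2k}\varepsilon^{-3}\rceil,\qquad R=\lceil k/\varepsilon\rceil,\qquad\Lambda=K^R,\qquad\gamma=\varepsilon/n .
$$

• *Creating gaps.* Define the level $\ell(i)\ge0$ of a site by
$$
K^{-\ell(i)-1}<g_i\le K^{-\ell(i)}.
$$
Since $\sum_ig_i\le k$, there is a residue $r$ modulo $R$ such that the sites with $\ell(i)\equiv r$ have total degree at most $\varepsilon$. Discard these sites, and also those with $g_i<\gamma$.

Replace by zero every term that meets a discarded site. Keep its weight and the remaining part of its support, so that the degrees of the remaining sites do not change. The resulting Hamiltonian $\widetilde H$ on the remaining sites satisfies
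$$
|E_0(\widetilde H)-E_0(H)|\le2\varepsilon. \tag{C.2}
$$

The discarded levels cut the others into runs of at most $R-1$ consecutive levels. Let $V_1,\dots,V_s$ be the nonempty sets of remaining sites that correspond to these runs, in order of increasing level. Levels in different classes differ by at least $2$, so the hypothesis of Proposition 5.1 holds. By the choice of $K$, there is a vector $\Phi=\bigotimes_a\Phi_a$ with
$$
\langle\Phi,\widetilde H\Phi\rangle\le E_0(\widetilde H)+\varepsilon .
$$
Within one class, degrees differ by a factor of at most $\Lambda$.

• *Copying the classes.* Let $G_a=\max_{i\in V_a}g_i\ge\gamma$. Take $n_a=\lceil G_a/\gamma\rceil\le2G_a/\gamma$ copies of $V_a$. The total number of sites is
$$
\sum_an_a|V_a|\le\frac2\gamma\sum_aG_a|V_a|\le\frac{2k\Lambda}\gamma=:n' .
$$
Let $z=(z_a)$ select one copy of each class, and let $\widetilde H^z$ be $\widetilde H$ acting on the selected copies. Define $\widehat H=\mathbb E_z\widetilde H^z$, with $z$ uniform.

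Every $\widetilde H^z$ is bounded below by $E_0(\widetilde H)$. If every copy of $V_a$ is put in the state $\Phi_a$, every $\widetilde H^z$ has expectation $\langle\Phi,\widetilde H\Phi\rangle$. Therefore
$$
E_0(\widetilde H)\le E_0(\widehat H)\le E_0(\widetilde H)+\varepsilon. \tag{C.3}
$$

• *Sampling the terms.* Draw $e$ with probability $w_e$, and draw $z$ uniformly and independently. Let $h$ be the term $e$ of $\widetilde H^z$, divided by $w_e$. Then $\|h\|\le1$ and $\mathbb Eh=\widehat H$. A given copy of a site $i\in V_a$ lies in the support of $h$ with probability $g_i/n_a\le\gamma$.

Take $m'=\lceil64\,n'\varepsilon^{-2}\ln d\rceil$ independent samples. By (C.1), their average is within $\varepsilon$ of $\widehat H$ in norm, except with probability at most $2d^{-n'}\le1/100$.

• *Removing crowded terms.* Set
$$
\Delta_0=128\,k\Lambda\varepsilon^{-2}\ln d+1\ge m'\gamma,\qquad\Delta=\lceil20k\Delta_0/\varepsilon\rceil .
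$$
Call a sample *crowded* if it shares a site with at least $\Delta$ other samples. Given one sample, the expected number of others that share a site with it is at most $k\Delta_0$. By Markov's inequality, it is crowded with probability at most $\varepsilon/20$. By Markov's inequality again, at most $\varepsilon m'$ samples are crowded, except with probability at most $1/20$.

Replace the crowded samples by zero terms with empty support, and let $H'$ be the resulting average. Every site now lies in at most $\Delta$ terms. With probability at least $9/10$, we have $\|H'-\widehat H\|\le2\varepsilon$. Together with (C.2) and (C.3), this gives
$$
|E_0(H')-E_0(H)|\le5\varepsilon .
$$

Finally, $\ln\Delta=O(R\ln K)=O(k^2\varepsilon^{-1}\ln(d/\varepsilon))$. For fixed $k,d,\varepsilon$, both $n'$ and $m'$ are $O(n)$. The algorithm only computes the classes, draws the samples and removes the crowded ones. It never constructs $\Phi$ or $\widehat H$, and it runs in polynomial time. $\square$
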